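\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{On proper holomorphic mappings of Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32G15, Secondary 30F60, 32H35}
\keywords{Teichm\"uller space; Teichm\"uller distance; Proper holomorphic mapping; Holomorphic correspondence; Bers boundary}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{\bf Remark}

\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}

\begin{document}

\begin{abstract}
We prove that a proper holomorphic mapping between two Teichm\"uller spaces of the same finite dimension at least two is biholomorphic.
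More generally, every irreducible proper holomorphic correspondence between them is the graph of a biholomorphic mapping.
It follows that the only normal complex spaces which are proper holomorphic images of such a Teichm\"uller space are its quotients by finite groups.
These are counterparts of theorems of Alexander and Rudin on the ball.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a Riemann surface of finite type.
Its Teichm\"uller space $T(X)$ is biholomorphic to a bounded domain in $\C^N$.
Our subject is the proper holomorphic mappings defined on this domain.

The basic question is whether a proper holomorphic mapping of $T(X)$ to itself has to be an automorphism.
For $N=1$, finite Blaschke products show that it does not.
In higher dimensions, the same question has a positive answer for several classes of domains.
Alexander proved this for the ball (\cite{Al77}), Tumanov and Henkin for the irreducible classical domains (\cite{TH82}), and Bedford and Bell for bounded pseudoconvex domains with real analytic boundary (\cite{BB82}).
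Rudin went further and showed that a proper holomorphic mapping of the ball onto a domain is a quotient by a finite group (\cite{Ru82}).
These results depend on a regular or explicitly known boundary.
The space $T(X)$ with $N\geq2$ is not homogeneous and has no convex realization (\cite{Ma18}, \cite{GM20}); see \cite{LPW26} for recent local obstructions.
As far as we know, the question has been open for every such Teichm\"uller space.

Rigidity is known for holomorphic mappings of Teichm\"uller spaces under other hypotheses.
Royden \cite{Ro71} and Earle and Kra \cite{EK74} determined the biholomorphic mappings.
Gekhtman and Greenfield \cite{GG22} treated isometric submersions, Benirschke and Serv\'an \cite{BS24} isometric embeddings, and Antonakoudis, Aramayona and Souto \cite{AAS18} mappings which descend to moduli spaces.
The closest earlier result on proper mappings is due to Tanigawa, who showed that a polydisk of dimension at least two has no proper holomorphic mapping into $T(X)$ (\cite{Ta93}).

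In this paper, we answer the question for all $N\geq2$, and we allow the mappings to be multivalued.
We show that an irreducible proper holomorphic correspondence between Teichm\"uller spaces of dimension $N\geq2$ is the graph of a biholomorphic mapping (Theorem \ref{main}).
In particular, proper holomorphic self-mappings are automorphisms (Corollary \ref{alex}).
On the way, we obtain an extension theorem for biholomorphic mappings defined near a single point of the Bers boundary (Theorem \ref{local}).
We then determine the proper holomorphic images of $T(X)$ (Theorem \ref{rudin}).
For a closed surface of genus at least four, every proper holomorphic mapping of $T(X)$ to a connected complex manifold of the same dimension is biholomorphic (Corollary \ref{four}).

Our starting point is Amano's comparison of two Jenkins-Strebel rays with a common end point (\cite{Am13}).
His upper estimate rests on the fact that a twist can be absorbed in a long annulus with almost no dilatation.
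We use this part of his construction to tell the thin part from the thick part in holomorphic terms.
If a local biholomorphic mapping sent thick points to thinner and thinner points, such twists would give a non-discrete group of automorphisms.
As in his lower estimate, we use Kerckhoff's formula to compare two approaches to the boundary.
We also borrow three older devices.
Rescaling at the boundary and pushing plurisubharmonic functions forward are standard in the study of proper mappings (see \cite{Fo93}).
Applying Fatou's theorem to traces on the Bers slice is due to Shiga \cite{Sh84}; see also \cite{Ta93}.

\section{Background}

\subsection{Teichm\"uller spaces}
Let $X$ have genus $g$ and $n$ punctures.
We write $T=T(X)$ and assume $N=3g-3+n\geq2$.
We denote by $d$ the Teichm\"uller distance, which is one half of the logarithm of the least dilatation, and by $B(x,R)$ its open balls.
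Closed bounded sets are compact.
We fix a base point $o\in T$ and denote by $\mathcal O$ its orbit under the mapping class group.
For a second Teichm\"uller space $T'$ of dimension $N$, we use the notation $d$, $o'$, $\mathcal O'$.

The unit disk $\D$ carries the Poincar\'e distance for which $0$ and $\zeta$ are at distance $\artanh|\zeta|$.
Every Teichm\"uller geodesic lies in a {\it Teichm\"uller disk}, which is a holomorphic isometric embedding $\tau:\D\to T$.

\begin{thm}{\rm (\cite{Ro71}, \cite{EK74})}\label{royden}
The distance $d$ is the Kobayashi distance of $T$.
For $N\geq2$, the group $\Aut(T)$ of biholomorphic self-mappings acts properly discontinuously on $T$.
\end{thm}

In particular, biholomorphic mappings are isometries.
Let $f:B(z,\rho)\to T'$ be holomorphic and $w\in B(z,\rho)$.
Restricting $f$ to a Teichm\"uller disk through $z$ and $w$, we get
\begin{equation}\label{schwarz}
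\tanh d(f(z),f(w))\leq\frac{\tanh d(z,w)}{\tanh\rho}.
\end{equation}

\begin{lemma}\label{limit}
Let $u_k$ and $v_k$ be holomorphic mappings from open subsets of $T$ to $T'$, and from open subsets of $T'$ to $T$, respectively.
Suppose that on each bounded set, $v_k\circ u_k$ and $u_k\circ v_k$ are defined and equal to the identity for large $k$.
If $u_k(o)$ is bounded, then a subsequence of $u_k$ converges to a biholomorphic mapping $T\to T'$, uniformly on bounded sets.
\end{lemma}

\begin{proof}
By (\ref{schwarz}) and $v_k(u_k(o))=o$, both sequences are eventually bounded and equicontinuous on each bounded set.
Along a subsequence they have holomorphic limits, and these are inverse to each other.
\end{proof}

We need two more results on $T$.

\begin{thm}{\rm (\cite{Kr92}; see also \cite{Mi19})}\label{green}
For any $x\in T$, the function $\log\tanh d(x,\cdot)$ is plurisubharmonic on $T$.
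\end{thm}

\begin{thm}{\rm (\cite{KMS86})}\label{kms}
Let $\tau$ be a Teichm\"uller disk.
For almost every $\theta$, there is a sequence $r_k\to1$ such that $d(\tau(r_ke^{i\theta}),\mathcal O)$ is bounded.
\end{thm}

\begin{rem}
Theorem \ref{kms} for punctured surfaces follows from the closed case.
Indeed, take a closed branched cover of genus at least two which has local degree at least three at all points over the punctures.
Long essential annuli lift to long essential annuli, so a ray which diverges in the moduli space lifts to such a ray.
\end{rem}

\subsection{Extremal lengths}
We identify measured foliations with measured laminations, and denote by $\ext_x(\mu)$ the extremal length of $\mu$ at $x\in T$.
The intersection number $i(\cdot,\cdot)$ is continuous, and the set $\{\mu\mid\ext_o(\mu)=1\}$ is compact.
Kerckhoff's formula \cite{Ke80} and Minsky's inequality (see \cite{GaMa91}) give
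\begin{equation}\label{ext1}
\ext_y(\mu)\leq e^{2d(x,y)}\ext_x(\mu),\qquad
i(\mu,\nu)^2\leq\ext_x(\mu)\ext_x(\nu).
\end{equation}
For $x\neq y$, let $\mathcal F(x,y)$ be the projective class of that foliation of the geodesic from $x$ to $y$ whose extremal length decreases.
If $\mu$ represents $\mathcal F(x,y)$ and $\nu$ represents $\mathcal F(y,x)$, then
\begin{equation}\label{ext2}
\ext_y(\mu)=e^{-2d(x,y)}\ext_x(\mu),\qquad
i(\mu,\nu)^2=\ext_x(\mu)\ext_x(\nu).
\end{equation}
If the support of $\mu$ is minimal and filling, a non-zero $\nu$ satisfies $i(\mu,\nu)=0$ exactly when it has the same support.

\subsection{Twists in long annuli}
A Jenkins-Strebel ray and its image under the Dehn twist about one of its core curves have the same end point and the same moduli.
They are therefore asymptotic by \cite{Am13}.
We need a uniform version of this, which comes from the affine shear used there.

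\begin{lemma}\label{twist}
Let $y_k\in T$ satisfy $d(y_k,\mathcal O)\to\infty$.
For any $\varepsilon>0$, there are mapping classes $t_k$ such that $d(y_k,t_ky_k)\to\varepsilon$.
\end{lemma}

\begin{proof}
By Mumford's compactness theorem and the collar lemma, $y_k$ contains an essential non-peripheral annulus of modulus $M_k\to\infty$.
Write it as $\{u+iv\mid 0<v<M_k\}/\mathbb Z$.
The shear $u+iv\mapsto u+v/M_k+iv$, extended by the identity, represents a Dehn twist $D_k$.
Its dilatation gives
\[
d(y_k,D_ky_k)\leq\arsinh\frac1{2M_k}\leq\frac1{2M_k}.
\]
The orbit $\{D_k^jy_k\}_{j\geq0}$ is unbounded.
Let $t_k$ be the first power of $D_k$ which moves $y_k$ by at least $\varepsilon$.
It moves $y_k$ by at most $\varepsilon+1/(2M_k)$.
\end{proof}

\subsection{The Bers boundary}
From now on, $T$ and $T'$ are bounded domains in $\C^N$ through Bers embeddings.
Limits and neighborhoods of boundary points are taken in $\C^N$.
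Each $\varphi\in\C^N$ has a holonomy representation $\rho_\varphi$ of $\pi_1(X)$.
For a non-trivial and non-peripheral $\gamma\in\pi_1(X)$, the function
\[
\chi_\gamma(\varphi)=\tr^2\rho_\varphi(\gamma)-4
\]
is entire and has no zero in $T$.
We denote by $\partial_0T$ the set of points of $\partial T$ at which no $\chi_\gamma$ vanishes.
These are the boundary groups without accidental parabolic elements.

By the theorems of Fatou and of F.\ and M.\ Riesz, a bounded holomorphic function on $\D$ has radial limits almost everywhere, and they are almost everywhere non-zero unless the function is zero.
We apply this to the coordinates and to the countably many $\chi_\gamma$.
It follows that almost all radial limits of a proper holomorphic mapping $\D\to T$ lie in $\partial_0T$ (cf.\ \cite{Sh84}).

Let $\mathcal C$ be the curve graph of $X$, and let $s(x)\in\mathcal C$ be a shortest closed geodesic on $x\in T$.
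The graph $\mathcal C$ is Gromov hyperbolic (\cite{MM99}), and its boundary is the space of minimal filling laminations (\cite{Kl99}).
Every $p\in\partial_0T$ has an ending lamination $\lambda_p\in\partial\mathcal C$.

\begin{thm}{\rm (\cite{BBCM13}, \cite{BCM12}, \cite{Kl99})}\label{conv}
Let $p\in\partial_0T$ and $x\in T$.
For a sequence $x_k\in T$, the following are equivalent:
\begin{enumerate}
\item $x_k\to p$;
\item $s(x_k)\to\lambda_p$ in $\mathcal C\cup\partial\mathcal C$;
\item $d(x,x_k)\to\infty$, and every accumulation point of $\mathcal F(x,x_k)$ has support $\lambda_p$.
\end{enumerate}
\end{thm}

\begin{rem}
By \cite[Theorem 1.1]{BBCM13}, the limit of a convergent sequence $x_k$ has the ending lamination $\lambda\in\partial\mathcal C$ if and only if $s(x_k)\to\lambda$.
Together with the compactness of $\overline T$ and the ending lamination theorem \cite{BCM12}, this shows that the first two conditions are equivalent.
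The equivalence of the last two is \cite[Theorem 1.1]{Kl99}.
\end{rem}

Since $s(\mathcal O)$ is coarsely dense in $\mathcal C$, every point of $\partial_0T$ is a limit of points of $\mathcal O$.

An {\it $L$-chain} is a finite sequence in $\mathcal O$ whose consecutive points are at distance at most $L$.
Teichm\"uller geodesics and resolutions of hierarchies both follow geodesics of $\mathcal C$, in the following sense.

\begin{thm}{\rm (\cite{MM99}, \cite{MM00})}\label{mm}
There is $L>0$ with the following properties.
For $x,x'\in T$, the image under $s$ of the Teichm\"uller segment from $x$ to $x'$ lies within $L$ of a geodesic from $s(x)$ to $s(x')$.
If $x,x'\in\mathcal O$, the same holds for some $L$-chain from $x$ to $x'$.
\end{thm}

\subsection{Proper holomorphic correspondences}\label{corr}

\begin{defi}
A {\it proper holomorphic correspondence} between $T$ and $T'$ is a non-empty closed analytic subset $V\subset T\times T'$ of pure dimension $N$ such that the projections $\pi:V\to T$ and $\pi':V\to T'$ are proper.
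We write $V(x)=\{y\mid(x,y)\in V\}$ and $V^{-1}(y)=\{x\mid(x,y)\in V\}$.
\end{defi}

The fibers are compact analytic subsets of $\C^N$, so they are finite.
Thus $\pi$ is an analytic cover (see \cite[\S\S3--4]{Ch89}).
This means that there are an integer $m\geq1$ and an analytic subset $E\subsetneq T$ with the following properties.
Over $T-E$, the set $V$ is locally a union of $m$ disjoint graphs of holomorphic mappings.
The set $\pi^{-1}(E)$ is nowhere dense in $V$.
Every $V(x)$ has at least one and at most $m$ points.
We denote by $m'$ and $E'$ the corresponding objects for $\pi'$.

\section{Proof of Theorem}
The following is our main result.

\begin{thm}\label{main}
Let $T$ and $T'$ be Teichm\"uller spaces of the same finite dimension $N\geq2$.
Every irreducible proper holomorphic correspondence between $T$ and $T'$ is the graph of a biholomorphic mapping $T\to T'$.
\end{thm}

After two lemmas on the boundary, we show that a biholomorphic mapping defined near a point of $\partial_0T$ extends to all of $T$.
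We then prove a distance estimate for correspondences, and use it to find a branch to which the extension theorem applies.

\subsection{Pairs of sequences near the boundary}
We write
\[
(x|x')=\frac12\bigl(d(o,x)+d(o,x')-d(x,x')\bigr)
\]
for the Gromov product in $T$, and similarly in $T'$.
The relation between this product and intersection numbers was developed by Miyachi \cite{Mi14}.
We give a direct proof of what we need.

\begin{lemma}\label{product}
Let $x_k\to p\in\partial_0T$.
A sequence $x'_k\in T$ converges to $p$ if and only if $(x_k|x'_k)\to\infty$.
In particular, $x'_k\to p$ if $d(x_k,x'_k)$ is bounded.
\end{lemma}

\begin{proof}
Put $a_k=d(o,x_k)$, $a'_k=d(o,x'_k)$, $d_k=d(x_k,x'_k)$ and $P_k=(x_k|x'_k)$.
We normalize all foliations by $\ext_o=1$.
Let $\mu_k$ and $\mu'_k$ represent $\mathcal F(o,x_k)$ and $\mathcal F(o,x'_k)$.

Suppose that $P_k\to\infty$.
Then $a'_k\geq P_k\to\infty$, and (\ref{ext1}) and (\ref{ext2}) give
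\[
i(\mu_k,\mu'_k)^2\leq\ext_{x_k}(\mu_k)\ext_{x_k}(\mu'_k)
\leq e^{-2a_k}e^{2d_k-2a'_k}=e^{-4P_k}\to0.
\]
The accumulation points of $\mu_k$ have support $\lambda_p$, so those of $\mu'_k$ do as well.
By Theorem \ref{conv}, $x'_k\to p$.

Conversely, suppose that $x'_k\to p$ and that $P_k\leq P$ along a subsequence.
Let $\nu_k$ and $\nu'_k$ represent $\mathcal F(x'_k,x_k)$ and $\mathcal F(x_k,x'_k)$.
Then
\[
i(\nu_k,\nu'_k)^2=\ext_{x_k}(\nu_k)\,e^{2d_k}\ext_{x'_k}(\nu'_k)
\geq e^{-2a_k+2d_k-2a'_k}\geq e^{-4P}.
\]
On the other hand,
\[
\ext_{x_k}(\nu_k)=e^{-2d_k}\ext_{x'_k}(\nu_k)\leq e^{2a'_k-2d_k}\leq e^{4P-2a_k}.
\]
Hence $i(\nu_k,\mu_k)^2\leq e^{4P-4a_k}\to0$.
In the same way, $i(\nu'_k,\mu'_k)\to0$.
Thus all accumulation points of $\nu_k$ and $\nu'_k$ have support $\lambda_p$.
This forces $i(\nu_k,\nu'_k)\to0$, a contradiction.
\end{proof}

It follows that if $x_k\to p\in\partial_0T$, then every neighborhood of $p$ contains $B(x_k,R)$ for each fixed $R$ and all large $k$.

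\begin{lemma}\label{connect}
Let $A$ be a neighborhood of $p\in\partial_0T$.
There is an open neighborhood $A^*\subset A$ of $p$ with the following properties.
\begin{enumerate}
\item Any two points of $\mathcal O\cap A^*$ are joined by an $L$-chain in $A$.
\item For any $x\in T\cap A^*$, there is a Teichm\"uller disk $\tau$ such that $\tau(0)=x$, $\tau([0,1))\subset A$, and $\tau(\zeta)\to p$ as $\zeta\to1$ in $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_k,x'_k\to p$.
Let $z_k$ be a point on the Teichm\"uller segment between them, or on the chain given by Theorem \ref{mm}.
Both $s(x_k)$ and $s(x'_k)$ tend to $\lambda_p$.
By Theorem \ref{mm} and the hyperbolicity of $\mathcal C$, so does $s(z_k)$.
Hence $z_k\to p$.
Therefore, for a small $A^*$, all such segments and chains with end points in $A^*$ lie in $A$.
This gives the first property.

For $x\in T\cap A^*$, the Hubbard-Masur theorem \cite{HM79} gives a Teichm\"uller disk with $\tau(0)=x$ such that $\mathcal F(x,\tau(r))$ has support $\lambda_p$ for $0<r<1$.
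The class $\mathcal F(x,\tau(re^{i\theta}))$ is independent of $r$ and continuous in $\theta$.
By Theorem \ref{conv}, $\tau(\zeta)\to p$ as $\zeta\to1$.
In particular, $\tau(r)\in A^*$ for $r$ near $1$, and so $\tau([0,1))\subset A$.
\end{proof}

\subsection{Local rigidity}
The next theorem is an analogue of the extension theorem of Poincar\'e and Alexander for the ball (\cite{Al74}).

\begin{thm}\label{local}
Let $A$ and $A'$ be open neighborhoods of $p\in\partial_0T$ and $q\in\partial_0T'$.
Let $f:A\cap T\to T'$ and $h:A'\cap T'\to T$ be holomorphic.
Suppose that $f(x)\to q$ as $x\to p$, that $h(y)\to p$ as $y\to q$, and that $h\circ f$ and $f\circ h$ are the identity near $p$ and near $q$ respectively.
Then $f$ agrees near $p$ with a biholomorphic mapping $G:T\to T'$.
\end{thm}

\begin{proof}
We divide the proof into four steps.
In the first two, $x_k=g_ko$ is an arbitrary sequence in $\mathcal O$ tending to $p$, where the $g_k$ are mapping classes.
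We put $y_k=f(x_k)$, so that $y_k\to q$.

Fix $R>0$.
By Lemma \ref{product}, for large $k$, the mappings $h\circ f$ and $f\circ h$ are defined and equal to the identity on $B(x_k,R)$ and $B(y_k,R)$ respectively.
As this holds for every $R$, we can use (\ref{schwarz}) with $\rho\to\infty$.
It shows that $f$ and $h$ increase distances on these balls by at most $o(1)$.
Since they are inverse to each other,
\begin{equation}\label{almost}
\sup_{z,w\in B(y_k,R)}|d(h(z),h(w))-d(z,w)|\to0,
\end{equation}
and the same is true for $f$ on $B(x_k,R)$.

\smallskip
{\it Step 1. The distance $d(y_k,\mathcal O')$ is bounded.}

Otherwise we may assume that it tends to infinity.
Let $\varepsilon>0$, and take mapping classes $t_k$ of $T'$ as in Lemma \ref{twist}.
Put
\[
u_k=g_k^{-1}\circ h\circ t_k\circ f\circ g_k,\qquad
v_k=g_k^{-1}\circ h\circ t_k^{-1}\circ f\circ g_k.
\]
The isometries $t_k^{\pm1}$ move $y_k$ by a bounded amount.
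Hence, on each bounded subset of $T$, the mappings $u_k$ and $v_k$ are defined and inverse to each other for large $k$.
By (\ref{almost}),
\[
d(o,u_k(o))=d(h(y_k),h(t_ky_k))\to\varepsilon.
\]
Lemma \ref{limit} gives an element of $\Aut(T)$ which moves $o$ by exactly $\varepsilon$.
Since $\varepsilon>0$ is arbitrary, this contradicts Theorem \ref{royden}.

\smallskip
{\it Step 2. For any $R,\eta>0$, there is a neighborhood $A_1$ of $p$ with the following property.
For each $x\in\mathcal O\cap A_1$, we have $B(x,R)\subset A$, and there is a biholomorphic mapping $G_x:T\to T'$ with $d(f,G_x)\leq\eta$ on $B(x,R)$.}

Suppose that the property fails at every term of a sequence $x_k=g_ko\to p$.
By Step 1, there are mapping classes $g'_k$ of $T'$ such that $g'_ky_k$ is bounded.
Lemma \ref{limit} applies to $g'_k\circ f\circ g_k$ and $g_k^{-1}\circ h\circ(g'_k)^{-1}$.
A subsequence of the former converges to a biholomorphic mapping $\Phi$.
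For large $k$ in this subsequence, $(g'_k)^{-1}\circ\Phi\circ g_k^{-1}$ is within $\eta$ of $f$ on $B(x_k,R)$.
This is a contradiction.

\smallskip
{\it Step 3. There are an open neighborhood $A_2\subset A$ of $p$ and a biholomorphic mapping $G:T\to T'$ such that $d(f,G)$ is bounded on $\mathcal O\cap A_2$.}

Only finitely many automorphisms move $o$ by at most $1$, and none of them except the identity fixes $B(o,1)$ pointwise.
Hence there is $\eta>0$ such that an automorphism which moves every point of $B(o,1)$ by at most $2\eta$ is the identity.
By conjugation, the same holds for $B(x,1)$ with any $x\in\mathcal O$.

We apply Step 2 with this $\eta$ and $R=L+1$, and take $A_1\subset A$.
If $x,x'\in\mathcal O\cap A_1$ and $d(x,x')\leq L$, then $d(G_x,G_{x'})\leq2\eta$ on $B(x,1)$.
Therefore $G_x=G_{x'}$.
Let $A_2=A_1^*$ be given by Lemma \ref{connect}.
The set $\mathcal O\cap A_2$ is non-empty, and any two of its points are joined by an $L$-chain in $A_1$.
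So $G_x$ is the same mapping $G$ for all of them.

\smallskip
{\it Step 4. We have $f=G$ on $T\cap A_2^*$.}

Let $x\in T\cap A_2^*$, and take the disk $\tau$ of Lemma \ref{connect}.
Choose $0<\delta<1$ so that the image of $\Omega_0=\{\zeta\in\D\mid|\zeta-1|<\delta\}$ has its closure in $A_2$.
The connected set $[0,1)\cup\Omega_0$ lies in one component $\Omega$ of $\tau^{-1}(A_2)$.
The mapping
\[
w=f\circ\tau-G\circ\tau:\Omega\to\C^N
\]
is bounded and holomorphic.
For almost every $\theta$ with $|e^{i\theta}-1|<\delta$, the following hold:
$w$ has a radial limit at $e^{i\theta}$;
$\tau$ and $G\circ\tau$ have radial limits $p_\theta\in\partial_0T\cap A_2$ and $q_\theta\in\partial_0T'$;
and the conclusion of Theorem \ref{kms} is true.

Fix such a $\theta$.
Take $z_k=\tau(r_ke^{i\theta})$ with $r_k\to1$, and $x_k\in\mathcal O$ with $d(x_k,z_k)$ bounded.
By Lemma \ref{product}, $x_k\to p_\theta$, and $A_2$ contains balls about $x_k$ whose radii tend to infinity.
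Thus $d(f(z_k),f(x_k))$ is bounded by (\ref{schwarz}).
The distance $d(f(x_k),G(x_k))$ is bounded by Step 3, and $d(G(x_k),G(z_k))=d(x_k,z_k)$.
Therefore $d(f(z_k),G(z_k))$ is bounded.
Since $G(z_k)\to q_\theta$, Lemma \ref{product} gives $f(z_k)\to q_\theta$.

So the radial limit of $w$ is zero almost everywhere on a boundary arc of $\Omega_0$.
By the theorem of F.\ and M.\ Riesz, $w$ vanishes on $\Omega_0$, and hence on $\Omega$.
At $\zeta=0$ this says that $f(x)=G(x)$.
\end{proof}

\subsection{Distance estimate}
Let $V$ be a proper holomorphic correspondence, with the notation of \S\ref{corr}.
The next two lemmas also hold with the roles of $T$ and $T'$ exchanged.

\begin{lemma}\label{estimate}
For any $(x,y)\in V$ and $x_1\in T$, there is $y_1\in V(x_1)$ such that
\[
d(y,y_1)\leq d(x,x_1)+\frac12\log m.
\]
\end{lemma}

\begin{proof}
Since $\pi$ is proper and $\pi^{-1}(T-E)$ is dense in $V$, it suffices to treat distinct points $x,x_1\notin E$.
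Let $\tau$ be a Teichm\"uller disk with $\tau(0)=x$ and $\tau(r)=x_1$, where $r=\tanh d(x,x_1)$.
The set $\tau^{-1}(E)$ is discrete in $\D$.
On its complement, we define
\[
u(\zeta)=\sum_{y'\in V(\tau(\zeta))}\log\tanh d(y,y').
\]
This function is negative, and it is subharmonic by Theorem \ref{green} (we allow $u\equiv-\infty$).
So it extends subharmonically to $\D$.
One of the holomorphic branches of $V\circ\tau$ near $0$ takes the value $y$ at $0$.
Hence $u(\zeta)\leq\log|\zeta|+O(1)$ near $0$.
The maximum principle for $u(\zeta)-\log|\zeta|$ now gives $u(r)\leq\log r$.

Let $y_1$ be a point of $V(x_1)$ nearest to $y$.
Then $\tanh^md(y,y_1)\leq\tanh d(x,x_1)$.
With $a=e^{-2d(y,y_1)}$ and $b=e^{-2d(x,x_1)}$, this reads $m\artanh a\geq\artanh b$.
Since $\tanh$ is concave on $[0,\infty)$, we obtain $a\geq b/m$, as required.
\end{proof}

Taking $x_1=o$, we see that $d(o',y)-d(o,x)$ is bounded above on $V$, because $V(o)$ is finite.
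By symmetry, there is a constant $C$ such that
\begin{equation}\label{radial}
|d(o',y)-d(o,x)|\leq C\qquad\text{for all }(x,y)\in V.
\end{equation}
Let $\overline V$ be the closure of $V$ in $\C^N\times\C^N$.

\begin{lemma}\label{cont}
Let $(p,q)\in\overline V$ with $p\in\partial_0T$ and $q\in\partial_0T'$.
For every sequence $x_k\to p$ in $T$, there are $y_k\in V(x_k)$ with $y_k\to q$.
\end{lemma}

\begin{proof}
Take $(a_k,b_k)\in V$ tending to $(p,q)$.
By Lemma \ref{estimate}, there are $y_k\in V(x_k)$ with $d(b_k,y_k)\leq d(a_k,x_k)+\frac12\log m$.
Together with (\ref{radial}), this gives
\[
(b_k|y_k)\geq(a_k|x_k)-C-\frac14\log m.
\]
The right side tends to infinity by Lemma \ref{product}.
The same lemma in $T'$ shows that $y_k\to q$.
\end{proof}

\subsection{Separation of the branches}

\begin{lemma}\label{separate}
There are distinct points $p_1,\dots,p_{m'}\in\partial_0T$ and distinct points $q_1,\dots,q_m\in\partial_0T'$ such that all the pairs $(p_1,q_i)$ and $(p_j,q_1)$ belong to $\overline V$.
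\end{lemma}

\begin{proof}
The set $E^*=E\cup\pi(\pi'^{-1}(E'))$ is an analytic subset of $T$ of dimension less than $N$.
For $x\notin E^*$, we write
\[
V(x)=\{y_1,\dots,y_m\},\qquad V^{-1}(y_i)=\{x_{i1},\dots,x_{im'}\}.
\]
Fix $x_0\notin E^*$, and choose a linear form $\ell$ on $\C^N$ which is injective on each of these finite sets for $x=x_0$.
We consider the functions
\[
\prod_{i\neq j}\ell(y_i-y_j),\qquad
\prod_i\prod_{j\neq l}\ell(x_{ij}-x_{il}),\qquad
\prod_i\chi_{\gamma'}(y_i),\qquad
\prod_{i,j}\chi_\gamma(x_{ij})
\]
of $x$, where $\chi_\gamma$ and $\chi_{\gamma'}$ run over the functions which define $\partial_0T$ and $\partial_0T'$.
They do not depend on the numbering.
They form a countable family of bounded holomorphic functions on $T-E^*$, and none of them vanishes at $x_0$.

Let $\tau$ be a Teichm\"uller disk with $\tau(0)=x_0$.
The compositions of our functions with $\tau$ extend holomorphically over the discrete set $\tau^{-1}(E^*)$.
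Hence there is a radius of $\D$ which misses this set and along which all of them have non-zero limits.

Let $x$ run through a sequence tending to infinity on the image of this radius, and choose the numbering so that $x_{11}=x$.
After passing to a subsequence, all the points $y_i$ and $x_{ij}$ converge in $\C^N$.
By (\ref{radial}), their limits lie in $\partial T'$ and $\partial T$.
Put $q_i=\lim y_i$ and $p_j=\lim x_{1j}$.
The first two functions show that the $q_i$ are distinct and that the $p_j$ are distinct.
The remaining functions show that $q_i\in\partial_0T'$ and $p_j\in\partial_0T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be irreducible, and take the points of Lemma \ref{separate}.
Choose open Euclidean balls $U_i$ about $q_i$ with disjoint closures, and $W_j$ about $p_j$ with disjoint closures.

By Lemma \ref{cont}, there is an open neighborhood $A$ of $p_1$ such that $V(x)$ meets every $U_i$ for all $x\in A\cap T$.
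Since $V(x)$ has at most $m$ points, it consists of exactly one point in each $U_i$.
Let $f(x)$ be the point in $U_1$.
The mapping $f$ is continuous because $\pi$ is proper.
It is holomorphic outside $E$, and hence on all of $A\cap T$.
Lemma \ref{cont} also shows that $f(x)\to q_1$ as $x\to p_1$.

In the same way, for $y\in T'$ near $q_1$, the set $V^{-1}(y)$ has exactly one point $h(y)$ in $W_1$.
The mapping $h$ is holomorphic, and $h(y)\to p_1$ as $y\to q_1$.
For $x$ near $p_1$, we have $x\in V^{-1}(f(x))\cap W_1$, so that $h(f(x))=x$.
Likewise $f(h(y))=y$ for $y$ near $q_1$.

By Theorem \ref{local}, $f$ agrees with a biholomorphic mapping $G:T\to T'$ on a non-empty open set.
The analytic subset $\{x\in T\mid(x,G(x))\in V\}$ therefore equals $T$.
Thus $V$ contains the graph of $G$.
Both are irreducible of dimension $N$, so they coincide.
\end{proof}

\begin{cor}\label{alex}
Every proper holomorphic mapping between Teichm\"uller spaces of the same finite dimension $N\geq2$ is biholomorphic.
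\end{cor}

\begin{proof}
Its graph is an irreducible proper holomorphic correspondence.
\end{proof}

\begin{rem}
By \cite{Ro71} and \cite{EK74}, such a mapping is induced by a homeomorphism of surfaces, once the types $(1,2)$ and $(2,0)$ are replaced by $(0,5)$ and $(0,6)$ through the hyperelliptic involutions.
\end{rem}

\section{The proper images of Teichm\"uller spaces}
We now drop the assumption that the target is a Teichm\"uller space.
Here we need Theorem \ref{main} for correspondences, and not only for mappings.
The idea of studying the relation $F(x)=F(x')$ is Rudin's \cite{Ru82}.

\begin{thm}\label{rudin}
Let $\dim T\geq2$, and let $F:T\to Y$ be a proper holomorphic mapping onto a normal complex space.
Then $\Gamma=\{\gamma\in\Aut(T)\mid F\circ\gamma=F\}$ is finite, and $F$ induces a biholomorphic mapping $T/\Gamma\to Y$.
\end{thm}

\begin{proof}
The fibers of $F$ are compact analytic subsets of $\C^N$, so they are finite.
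The group $\Gamma$ preserves each of them, and is therefore finite by Theorem \ref{royden}.
There is a nowhere dense analytic subset $Z\subset Y$ such that $Y-Z$ is a manifold over which $F$ is an unbranched covering.

The two projections of the analytic set $W=\{(x,x')\mid F(x)=F(x')\}$ are proper.
Suppose that $F(x)=F(x')\notin Z$.
Near $(x,x')$, the set $W$ is the graph of a holomorphic mapping.
So $(x,x')$ lies on an irreducible component of $W$ of dimension $N$.
By Theorem \ref{main}, this component is the graph of an automorphism $\gamma$.
We have $\gamma\in\Gamma$ and $\gamma(x)=x'$.

Thus $\Gamma$ is transitive on the fibers over $Y-Z$.
The finite mapping $T/\Gamma\to Y$ is therefore biholomorphic over $Y-Z$.
Since $Y$ is normal, it is biholomorphic.
\end{proof}

\begin{cor}\label{four}
Let $X$ be closed of genus $g\geq4$, and let $Y$ be a connected complex manifold of dimension $3g-3$.
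Every proper holomorphic mapping $F:T(X)\to Y$ is biholomorphic.
\end{cor}

\begin{proof}
The mapping $F$ is finite, so it is onto by Remmert's proper mapping theorem.
Suppose that the group $\Gamma$ of Theorem \ref{rudin} is non-trivial.
It has a fixed point (\cite{Ke83}), near which $F$ is not injective.
Hence the Jacobian of $F$ vanishes on a non-empty hypersurface.
At a point with trivial stabilizer, $F$ is locally injective and so locally biholomorphic.
Therefore some element of $\Gamma$ of prime order $l$ has a fixed set of dimension $3g-4$.

This fixed set is the Teichm\"uller space of a quotient surface of genus $g_0$ with $r$ branch points, where
\[
2g-2=l(2g_0-2)+r(l-1).
\]
If $g_0\geq1$, its dimension $3g_0-3+r$ is at most $2g-2$.
If $g_0=0$, then $r=2+2g/(l-1)$, and the dimension is at most $2g-1$.
Both numbers are less than $3g-4$ for $g\geq4$, a contradiction.
\end{proof}

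\begin{rem}
The bound on the genus cannot be lowered to three.
A hyperelliptic involution in genus three fixes a smooth hypersurface of $T(X)$, so the quotient by it is a manifold.
\end{rem}

\section{The table of proper holomorphic mappings}
We collect the results for a proper holomorphic mapping $F$ of $T=T(X)$ onto $Y$.
The first row is classical.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
$T$ & $Y$ & $F$\\ \hline
$N=1$ & the disk & finite Blaschke product\\
$N\geq2$ & Teichm\"uller space & biholomorphic (Cor.\ \ref{alex})\\
$N\geq2$ & normal complex space & finite quotient (Thm.\ \ref{rudin})\\
$g\geq4$, $n=0$ & complex manifold & biholomorphic (Cor.\ \ref{four})
\end{tabular}
\end{center}

\end{document}
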